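\documentclass[10pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Gap Universality for Log-gases without Detailed Balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the bulk gaps of a randomly driven one-dimensional log-gas are asymptotically a function of the local density and the nearby noise alone. No invariant measure, level repulsion or condition on the initial data is needed. For Dyson Brownian motion with variable temperature and interaction strength, this gives the gap statistics of the Gaussian $\beta$-ensemble at the local value of $\beta$. For the active Dyson Brownian motion it gives a new universal bulk limit. Long sums of its gaps are Gaussian, and the variance predicted for weak activity is the correct one at every activity and temperature.
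\end{abstract}

\section{Introduction and motivation}

Dyson~\cite{Dy} described the eigenvalues of a diffusing matrix as a gas of charges on a line, and predicted that this gas equilibrates locally long before its density profile settles. His prediction became a method for proving universality in~\cite{ESY}, and related ideas gave universality for general $\beta$-ensembles~\cite{BEY}. Single gaps were reached in~\cite{EY} through a H\"older estimate for a discrete parabolic equation. In~\cite{BEYY} such an equation was obtained by subtracting two Dyson Brownian motions (DBM) driven by the same noise. This coupling led to local equilibrium for general density profiles~\cite{ES,LY}, and then to fixed energy statements~\cite{LSY} and sharp relaxation rates~\cite{Bo}. The infinite system is studied in~\cite{Ts,AL}. Very recently the limiting Sine$_\beta$ process~\cite{VV} has been characterized by loop equations~\cite{BH} and by DLR equations~\cite{As}.

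In all these works the gas has a single temperature, and the limit comes from an explicit Gibbs measure. Two well-studied extensions of the DBM have no such measure. The first is the class of Graczyk and Ma{\l}ecki~\cite{GM},
\begin{equation}\label{GM}
\dd\lambda_i=\frac1N\sum_{j\ne i}\frac{H(\lambda_i,\lambda_j)}{\lambda_i-\lambda_j}\,\dd t+f(t,\lambda_i)\,\dd t+\frac{\sigma(t,\lambda_i)}{\sqrt N}\,\dd B_i\,,
\end{equation}
which includes a log-gas in a temperature gradient. Its macroscopic behavior has a large literature, see~\cite{CL,BDLL} and the survey~\cite{SYY}. To our knowledge its local statistics are unknown when $H(x,x)/\sigma(t,x)^2$ depends on $x$.

The second is the \emph{active DBM} of Touzo, Le Doussal and Schehr (Model~II in~\cite{TLS1}),
\begin{equation}\label{active}
\dd\lambda_i=\frac1N\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j}+f(t,\lambda_i)\,\dd t+v\,\varsigma_i(t)\,\dd t+\frac{\sigma}{\sqrt N}\,\dd B_i\,,
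\end{equation}
where the signs $\varsigma_i(t)=\pm1$ flip independently. Its steady state in a harmonic trap is not explicit, and the usual mean field closure fails for it~\cite{TLS1}. Its fluctuations were computed in~\cite{TLS2} by linearizing in $v$, for $\sigma=0$ and vanishing flip rate; see also~\cite{TLS3}. That calculation predicts that a sum of $k$ gaps has variance of order $k$, against $\log k$ for random matrices. It is restricted to the regime where each gap stays close to its mean. At fixed $v$, even the existence of a local limit has been open.

In this paper we prove bulk gap universality for both models. Both follow from one pathwise statement, Theorem~\ref{main}: up to an error $N^{-c}$, each rescaled bulk gap is a fixed function of the local density and the noise. The function does not depend on the initial data, the external force or the law of the noise. A universality class is thus specified by the law of the noise near the observed particle.

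The main obstacle is that rigidity, in the form used in~\cite{EY,ES,LY,LSY}, is false for~\eqref{active}. In a window of $L$ particles the displacements are of order $L^{1/2}$ spacings. A H\"older estimate with a small exponent cannot remove a difference of this size. We prove a large-scale Lipschitz estimate instead, by an argument that is insensitive to small gaps.

\medskip
\noindent\emph{Notational conventions:} Constants $c,C>0$ do not depend on the large parameter, which is $N$ unless stated otherwise. An event has \emph{overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$. We set $\ell=N^\e$, with $\e>0$ fixed and arbitrarily small. We write $X\lesssim Y$ or $X=\tO(Y)$ if $|X|\le\ell^CY$ for large $N$, with $C$ independent of $\e$. Points of the upper half plane are written $z=E+\ii\eta$.

\section{Main results}

We use microscopic units: space and time in~\eqref{GM} and~\eqref{active} are multiplied by $N$. The observation time is $0$ and the observed particle has label $0$.

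\subsection{The driven log-gas}

Let $(B_i)_{i\in\Z}$ be independent Brownian motions for a filtration indexed by $t\le0$. A \emph{noise} is a family $\xi=(\xi_i)_{i\in\Z}$ with $\dd\xi_i=\sigma_i\,\dd B_i+u_i\,\dd t$, where $\sigma_i$ and $u_i$ are progressively measurable. Only its increments matter. We call it \emph{admissible} if there are constants $A\ge1$ and $A_p$ such that
\begin{equation}\label{adm}
|\sigma_i|\le A\,,\qquad \E\sup_{s-1\le t\le s}\Big|\sum_{i\in J}u_i(t)\Big|^p\le A_p|J|^{p/2}\,,
\end{equation}
for all $p\ge2$, $s\le0$ and finite intervals $J\subset\Z$. A noise given on a bounded set of labels and times is extended by $\sigma_i=u_i=0$.

For an interval $I\subset\Z$ with $N$ elements and a progressively measurable field $b$, consider
\begin{equation}\label{sde}
\dd x_i=\sum_{j\in I\setminus\{i\}}\frac{\dd t}{x_i-x_j}+b(t,x_i)\,\dd t+\dd\xi_i\,,\qquad i\in I\,.
\end{equation}
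A \emph{solution} is continuous, adapted and ordered, $x_i\le x_{i+1}$. To allow collisions we read the interaction as $\dd k_i=\sum_{j<i}\dd\Gamma_{ji}-\sum_{j>i}\dd\Gamma_{ij}$, for some continuous nondecreasing functions with
\begin{equation}\label{Gamma}
(x_j-x_i)\,\dd\Gamma_{ij}=\dd t\,,\qquad i<j\,.
\end{equation}
Thus $\dd\Gamma_{ij}$ is $\dd t/(x_j-x_i)$ plus a nonnegative measure carried by $\{x_i=x_j\}$. Every ordered solution in the usual sense with $\int\dd t/(x_{i+1}-x_i)<\infty$ is included. We write $b_i=b(t,x_i)$, and we denote the Stieltjes transform by
\[
m_t(z)=\sum_{i\in I}\frac1{x_i(t)-z}\,.
\]

\subsection{The reference system}

For $n\ge1$ and $\varrho>0$, let $y=y^{n,\varrho}$ solve~\eqref{sde} on $[-\sqrt n,0]$ with labels $|i|\le n$, with $b=0$, and with $y_i(-\sqrt n)=i/\varrho$. Set
\[
Y_j^{n,\varrho}(\xi)=y_j(0)-y_0(0)\,.
\]
By Lemma~\ref{lem:map} below, this is a deterministic continuous function of $\varrho$ and of the noise in a finite space-time box.

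\subsection{Main result}

\begin{theorem}\label{main}
Let $\xi$ be admissible, let $\alpha\in(0,1/2]$ and let $D>0$.
\begin{itemize}
\item[(a)] Almost surely $Y_j^\varrho(\xi)=\lim_{n\to\infty}Y_j^{n,\varrho}(\xi)$ exists for all $j$, locally uniformly in $\varrho>0$, and
\[
\P\Big(\sup_{1/A\le\varrho\le A}\ \max_{|j|\le n^{1/90}}\big|Y_j^{n,\varrho}(\xi)-Y_j^\varrho(\xi)\big|>n^{-1/90}\Big)\le Cn^{-D}\,.
\]
\item[(b)] Let $x$ be any solution of~\eqref{sde} on $[-T,0]$, with $0\in I$ and $T\ge N/A$. Define the local density $\widehat\varrho=\pi^{-1}\im m_0(x_0(0)+\ii\sqrt N)$. Let $\Xi$ be the event that $\widehat\varrho\ge1/A$, that $|x_0(0)|\le N/2$, and that for all $s,t\in[-T,0]$,
\begin{equation}\label{drift}
\begin{aligned}
|b(t,E)|&\le A(1+|E|/N)\,,&&E\in\R\,,\\
|b(t,E)-b(s,E')|&\le AN^{-\alpha}(1+|t-s|+|E-E'|)^\alpha\,,\quad&&|E|,|E'|\le N\,.
\end{aligned}
\end{equation}
Then
\[
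\P\Big(\Xi\cap\Big\{\max_{|j|\le N^{\alpha/160}}\big|x_j(0)-x_0(0)-Y_j^{\widehat\varrho}(\xi)\big|>N^{-\alpha/160}\Big\}\Big)\le CN^{-D}\,.
\]
\end{itemize}
The constant $C$ depends only on $A$, $(A_p)$, $\alpha$ and $D$.
\end{theorem}

Convergence in law of sequences indexed by $j\in\Z$ is meant in the product topology. For noises we normalize $\xi_i(0)=0$ and use locally uniform convergence in each coordinate.

\begin{corollary}\label{cor}
Consider a sequence of solutions as in Theorem~\ref{main}(b), with common constants, such that~\eqref{drift} has probability $1-o(1)$. Suppose that $x_0(0)/N\to0$ and $N^{-1}\sum_i\delta_{x_i(0)/N}\to\mu$ in probability, where $\mu$ is deterministic and has near $0$ a continuous density with value $\varrho>0$ at $0$. If the noises converge in law to an admissible noise $\xi$, then $(x_j(0)-x_0(0))_j$ converges in law to $(Y_j^\varrho(\xi))_j$.
\end{corollary}

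\begin{remark}
These are single gap statements, with no average over labels or times. The coefficients $\sigma_i$ may vanish, may vary from particle to particle and may depend on the solution. We do not treat the edge, or correlation functions at a fixed energy.
\end{remark}

\subsection{Non-equilibrium models and universality}

Let $\lambda_1\le\dots\le\lambda_N$ solve~\eqref{GM} or~\eqref{active} on $[0,t_0]$, with $t_0>0$ fixed. We say that labels $k=k_N$ are \emph{in the bulk at $E$ with density $\varrho$} if the following holds. The empirical measure at time $t_0$ converges in probability to a deterministic probability measure $\mu$, which has near $E$ a continuous density with value $\varrho>0$ at $E$, and $k/N\to\mu((-\infty,E])$. This is a purely macroscopic condition.

Let $\lambda^G$ be the Gaussian $\beta$-ensemble, with density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp(-\beta N\sum_i\lambda_i^2/4)$, and let $\varrho_{sc}$ be the semicircle density on $[-2,2]$.

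\begin{theorem}\label{thm:GM}
In~\eqref{GM}, let $H$ be smooth and bounded with all its derivatives, not necessarily symmetric, with $\inf_xH(x,x)>0$. Let $f$ be locally H\"older continuous with $|f(t,x)|\le C(1+|x|)$, and let $\sigma$ be bounded and continuous. Take any ordered solutions with $\int\dd t/(\lambda_{i+1}-\lambda_i)<\infty$. Let $k$ be in the bulk at $E$ with density $\varrho$, suppose that $\sigma(t_0,E)\ne0$, and set
\[
\beta=\frac{2H(E,E)}{\sigma(t_0,E)^2}\in(0,\infty)\,.
\]
Let $k'/N\to\int_{-2}^{E'}\varrho_{sc}$ with $|E'|<2$. Then the sequences
\[
\big(N\varrho\,(\lambda_{k+j}(t_0)-\lambda_k(t_0))\big)_j\qquad\text{and}\qquad\big(N\varrho_{sc}(E')(\lambda^G_{k'+j}-\lambda^G_{k'})\big)_j
\]
converge in law to the same limit.
\end{theorem}

Existence of solutions to~\eqref{GM} is studied in~\cite{CL,GM}. For the active model, let $\xi^{\sigma,v,\gamma}$ be the noise $\dd\xi_i=\sigma\,\dd B_i+v\varsigma_i\,\dd t$. Here the $\varsigma_i$ are independent stationary uniform signs, independent of $B$, which flip at rate $\gamma\ge0$.

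\begin{theorem}\label{thm:active}
In~\eqref{active}, fix $\sigma,v\ge0$ and let $f$ be as in Theorem~\ref{thm:GM}. Let the $\varsigma_i$ be as above, with flip rate $\gamma_N$ such that $\gamma_N/N\to\gamma\in[0,\infty)$.
\begin{itemize}
\item[(a)] If $k$ is in the bulk at $E$ with density $\varrho$, then $\big(N(\lambda_{k+j}(t_0)-\lambda_k(t_0))\big)_j$ converges in law to $(Y_j^\varrho(\xi^{\sigma,v,\gamma}))_j$.
\item[(b)] If $f(t,x)=-x/2$ and the process is stationary, then $\mu$ is the semicircle law. Thus (a) applies at every $|E|<2$, with $\varrho=\varrho_{sc}(E)$.
\item[(c)] If $\gamma=0$, in particular if $\gamma_N$ is fixed, then as $j\to\infty$,
\begin{equation}\label{clt}
\frac{Y_j^\varrho(\xi^{\sigma,v,0})-j/\varrho}{\sqrt j}\ \Longrightarrow\ \mathcal N\Big(0,\frac{v^2}{\pi^2\varrho^4}\Big)\,.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
At the center of the trap $\varrho=1/\pi$, so the variance in~\eqref{clt} is $\pi^2v^2$. In our units this is the coefficient found to leading order in $v$ in~\cite{TLS2}. It therefore has no corrections in $v$ or $\sigma$. The Gaussian $\beta$-ensembles correspond to $v=0$, where the limit in~\eqref{clt} is zero. Hence for $v>0$ and $\gamma=0$ the bulk limit differs from theirs for every $\beta$.
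\end{remark}

\subsection{Strategy of the proof of Theorem~\ref{main}}

In Section~\ref{sec:local} we prove a local law with error $\eta^{-1/2}$ by following $m_t$ along characteristics, as in~\cite{HL}. The forces $u_i$ are of order one and are correlated with the positions. They average out because the particles in an interval have consecutive labels, so that summation by parts applies. We then remove the local mean velocity by a linear shift and compare with a local reference dynamics, two devices used in~\cite{ES}. The two systems share the same noise, as in~\cite{BEYY}.

The comparison is made in Section~\ref{sec:gap}. We first prove an energy inequality for the difference $w=x-y$. Its cutoff is built into a Bregman divergence, which gives every singular term a good sign. The inequality shows that $w$ is close to its local averages. These averages are transported along characteristics, like the observable of~\cite{Bo}, and hence vary slowly. Together the two facts give a self-improving bound on the slope of $w$. This follows the pattern of large-scale regularity in homogenization~\cite{AvL}; for Langevin dynamics with uniformly convex interactions see~\cite{FS,AD}. The limit $Y^\varrho$ is then obtained from a Cauchy sequence of coupled systems, as was done at the edge in~\cite{La}.

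Corollary~\ref{cor} and Theorems~\ref{thm:GM} and~\ref{thm:active} are deduced in the appendices.

\section{Concepts}

\subsection{The solution map}

The following is a version of results in~\cite{Ce,CL}. For a pair $i<j$ we write $\Delta x=x_j-x_i$.

\begin{lemma}\label{lem:map}
Let $\zeta:[t_1,t_2]\to\R^I$ be continuous, with $\zeta_i(t_1)$ strictly increasing in $i$. There is a unique continuous ordered path $x=\zeta+k$ with $k(t_1)=0$ and $k$ as in~\eqref{Gamma}. It depends continuously and non-anticipatively on $\zeta$. Adding a constant vector of supremum norm $\delta$ to $\zeta$ changes each $x_i$ by at most $\delta$.
\end{lemma}

\begin{proof}
Put $a_i=(2\|\zeta\|_\infty+1)i$. Then
\[
\tfrac12\dd|k-a|^2=\sum_{i<j}(\Delta x-\Delta\zeta-\Delta a)\,\dd\Gamma_{ij}\le N^2\dd t-\sum_{i<j}\dd\Gamma_{ij}\,,
\]
which bounds $k$ and $\Gamma$. For two solutions, \eqref{Gamma} gives
\begin{equation}\label{mono}
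(\Delta x-\Delta x')(\dd\Gamma_{ij}-\dd\Gamma'_{ij})=2\,\dd t-\Delta x\,\dd\Gamma'_{ij}-\Delta x'\,\dd\Gamma_{ij}\le0\,.
\end{equation}
Hence $|k-k'|^2\le4\|\zeta-\zeta'\|_\infty\sum_{i<j}\int(\dd\Gamma_{ij}+\dd\Gamma'_{ij})$. This proves uniqueness and continuity on every $[t_1,t]$. If $\zeta-\zeta'$ is constant, \eqref{mono} also shows that $\sum_i(x_i-x_i'-\delta)_+^2$ is nonincreasing, which gives the last claim.

For smooth $\zeta$ the ordinary differential equation has a global solution, since $x$ is bounded and $-\sum_{i<j}\log\Delta x$ has time derivative at most $|\dot\zeta|^2/4$. For general $\zeta$, the solutions for smooth approximations converge uniformly. Any weak limit of their measures $\dd\Gamma_{ij}$ satisfies~\eqref{Gamma}. It has no atoms, because $\sum_{i<j}(j-i)\,\dd\Gamma_{ij}=\sum_ii\,\dd k_i$ and $k$ is continuous.
\end{proof}

\subsection{Linear statistics and high probability estimates}

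For a smooth function $\varphi$, It\^o's formula and~\eqref{Gamma} give
\begin{equation}\label{ito}
\dd\sum_i\varphi(x_i)=\bigg[\frac12\sum_{i\ne j}\frac{\varphi'(x_i)-\varphi'(x_j)}{x_i-x_j}+\sum_i\Big((b_i+u_i)\varphi'(x_i)+\frac{\sigma_i^2}2\varphi''(x_i)\Big)\bigg]\dd t+\sum_i\sigma_i\varphi'(x_i)\,\dd B_i\,.
\end{equation}

Probability enters the proof of Theorem~\ref{main} through two facts. First, by~\eqref{adm} and Markov's inequality, w.o.p.
\begin{equation}\label{sums}
\Big|\sum_{i\in J}u_i(t)\Big|\le\ell|J|^{1/2}\qquad\text{for all intervals }J\subset[-N^C,N^C]\text{ and }t\in[-N^C,0]\,.
\end{equation}
Suppose that a set of consecutive particles has at most $Mr$ members within distance $r$ of $E$, for every $r\ge\eta$. If $\varphi$ vanishes at infinity, integration by parts on each side of $E$ and~\eqref{sums} give, for the sum over this set,
\begin{equation}\label{abel}
\Big|\sum_iu_i\varphi(x_i)\Big|\le\ell\sqrt M\int_\R|\varphi'(x)|(\eta+|x-E|)^{1/2}\,\dd x\,.
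\end{equation}

Second, take at most $N^C$ continuous local martingales starting from zero. Then w.o.p.\ every member $\mathcal M$ of the family with $\langle\mathcal M\rangle\le N^C$ satisfies
\begin{equation}\label{mart}
\sup|\mathcal M|\le\ell\big(\langle\mathcal M\rangle^{1/2}+N^{-10}\big)\,.
\end{equation}
This follows from $\P(\sup|\mathcal M|>a,\ \langle\mathcal M\rangle\le V)\le2\exp(-a^2/2V)$ with dyadic $V$. Once~\eqref{mart} holds for a grid of parameters, we may select a parameter that depends on the whole trajectory.

\section{Localizing the dynamics}\label{sec:local}

In this section $x$ is either the solution in Theorem~\ref{main}(b), or the reference system with $N=2n+1$, $T=\sqrt n$ and $\varrho\in[1/A,A]$. We may assume $T\le N$. All claims are made on the event~\eqref{drift}.

\subsection{Discrete characteristics}

Set $\eta_*=\ell^{10}$.

\begin{lemma}\label{lem:step}
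Fix $M\ge1$. The following holds w.o.p.\ for all $[t-\tau,t]\subset[-T,0]$ with $\tau\le1$, all $|E|\le3N/4$ and all $\eta_*\le\eta\le N$. If $\im m_s(E+\ii r)\le M$ for $s\in[t-\tau,t]$ and $r\ge2\eta$, then $|m_t(z)|\le CM\log(2N/\eta)$ and
\begin{equation}\label{step}
\big|m_{t-\tau}\big(z+\tau(m_t(z)-b(t,E))\big)-m_t(z)\big|\le\ell^2\eta^{-3/2}+CMN^{-\alpha}\eta^{\alpha-1}\,.
\end{equation}
Here $C$ is independent of $M$, and the last term is absent if $b=0$.
\end{lemma}

\begin{proof}
At most $4Mr$ particles lie within distance $r\ge\eta$ of $E$. Hence, for $|z'-z|\le\eta/2$ and $p>1$,
\[
\sum_i|x_i-z'|^{-p}\le C_pM\eta^{1-p}\,,\qquad\sum_i|x_i-z'|^{-1}\le CM\log(2N/\eta)\,.
\]
Write $b_*=b(t,E)$. By~\eqref{ito},
\[
\dd m_s(z')=\bigg[(m_s-b_*)\partial_zm_s+\sum_i\frac{\sigma_i^2-1}{(x_i-z')^3}-\sum_i\frac{b_i-b_*+u_i}{(x_i-z')^2}\bigg]\dd s-\sum_i\frac{\sigma_i\,\dd B_i}{(x_i-z')^2}\,.
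\]
The first sum is $O(M\eta^{-2})$. By~\eqref{drift}, $|b_i-b_*|\le C(|x_i-z'|/N)^\alpha+C|x_i-z'|/N$, so these terms contribute $O(MN^{-\alpha}\eta^{\alpha-1})$. The forces $u_i$ contribute $O(\ell\sqrt M\eta^{-3/2})$ by~\eqref{abel}. The martingale has quadratic variation $O(M\eta^{-3})$ on $[t-\tau,t]$.

We apply~\eqref{mart} with $z'$ and the end times on a grid of mesh $N^{-10}$. Rounding the times outwards adds only $O(N^{-9})$ to the quadratic variation. We obtain, for $s\in[t-\tau,t]$,
\begin{equation}\label{int}
m_t(z')-m_s(z')=\int_s^t(m_r-b_*)\partial_zm_r(z')\,\dd r+O\big(\ell M\eta^{-3/2}+MN^{-\alpha}\eta^{\alpha-1}\big)\,.
\end{equation}
The displayed terms are $N^3$-Lipschitz in $z'$, so~\eqref{int} also holds off the grid. In particular $m_s-m_t=O(\ell/\eta)$ on the disc, and $\partial_z(m_s-m_t)(z)=O(\ell/\eta^2)$. For $s=t-\tau$ and $z'=z$ the integral is therefore
\[
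\tau(m_t(z)-b_*)\,\partial_zm_{t-\tau}(z)+O(\ell M\eta^{-2}\log N)\,.
\]
Taylor's formula, with $\partial_z^2m_{t-\tau}=O(M\eta^{-2})$, gives~\eqref{step}.
\end{proof}

The \emph{characteristic} from $(t,z)$ is obtained by iterating $(t,z)\mapsto(t-1,z+m_t(z)-b(t,\re z))$. A shorter last step allows it to end at a prescribed time. Suppose that the lemma applies along it, and that $\im m\ge c_0$ there, for a constant $c_0>0$. Each full step raises the height by at least $c_0$. Summing~\eqref{step}, the total change of $m$ between heights $\eta$ and $\eta'$ is at most
\begin{equation}\label{total}
Cc_0^{-1}\big(\ell^2\eta^{-1/2}+M(\eta'/N)^\alpha\big)\,.
\end{equation}

\subsection{Regularity of the density}

\begin{lemma}\label{lem:dens}
There is a constant $M$ such that w.o.p.\ $\im m_t(z)\le M$ for $t\in[-T/2,0]$, $|E|\le2N/3$ and $\eta\ge\eta_*$. For the reference system this holds for all $t\in[-T,0]$.
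\end{lemma}

\begin{proof}
Take $M$ large and set $\eta_0=4N/M$. For $\eta\ge\eta_0$ we have $\im m\le N/\eta\le M/4$. Let
\[
\mathcal D=\big\{(t,z):\ \eta_*\le\eta\le\eta_0\,,\ \ -T/2-\eta\le t\le0\,,\ \ |E|\le2N/3+\sqrt{N\eta}\,\big\}\,.
\]
Suppose that $\im m>M$ somewhere in $\mathcal D$. Choose such a point whose height is more than half the supremum of all such heights. Then the hypothesis of Lemma~\ref{lem:step} holds at every point of $\mathcal D$ that is at least as high.

Follow the characteristic from the chosen point while $\im m\ge M/2$. A step from height $\eta\le\eta_0$ raises the height by some $d\in[M/2,2M]$. It moves $E$ by at most $CM\log(2N/\eta)\le\frac d4\sqrt{N/\eta}$, since $N/\eta\ge M/4$ is large. So the characteristic can leave $\mathcal D$ only through the top. By~\eqref{total} with $c_0=M/2$, the total change of $m$ is bounded independently of $M$. Hence $\im m\ge M/2$ persists until the height exceeds $\eta_0$, a contradiction.

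For the reference system we use $-T\le t\le0$ in the definition of $\mathcal D$. The characteristic may then also end at time $-T$. There the particles form a lattice and $\im m\le M/4$, which is again a contradiction.
\end{proof}

The next proof is an approximate form of the subordination argument of~\cite{Bi}.

\begin{proposition}\label{prop:reg}
Let $T\ge N/A$. For every $c_0>0$ there are $c_1,C>0$ such that the following holds w.o.p. Suppose that $|E|\le N/2$, $\eta_*\le\eta\le r\le c_1N$ and $\im m_0(z)\ge c_0$. Then $|m_0(z)|\le C$. Moreover, for $t\in[-r,0]$ and $z'=E'+\ii\eta'$ with $|E'-E|\le r$ and $\eta_*\le\eta'\le r$,
\begin{equation}\label{reg}
|m_t(z')-m_0(z)|\le C\delta\,,\qquad\delta=\ell^2\min(\eta,\eta')^{-1/2}+(r/N)^{\alpha/2}\,.
\end{equation}
\end{proposition}

\begin{proof}
The set of pairs $(t,z')$ is connected, and $C\delta<c_0/4$ for small $c_1$. It therefore suffices to prove~\eqref{reg} under the assumption $\im m_t(z')\ge c_0/2$.

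By~\eqref{total}, the characteristics from $(0,z)$ and $(t,z')$ keep $\im m\ge c_0/4$ for a time $c_2N$, with $c_2$ small. They move horizontally by at most $Cc_2N\log(1/c_2)$, so they remain in the region of Lemma~\ref{lem:dens}. They end at height at least $c_0c_2N/4$, where $|m|\le N/\eta\le C$. Thus $|m|\le C$ along both.

Stop them at time $-\tau$, where $\tau=\sqrt{rN}$, at points $\omega$ and $\omega'$. Put $p=m_0(z)$ and $p'=m_t(z')$. By~\eqref{total}, \eqref{drift} and $r/\tau\le\delta$,
\[
m_{-\tau}(\omega)=p+O(\delta)\,,\qquad\omega=E+\tau(p-b(0,E))+O(\tau\delta)\,,
\]
and the same relations hold for $\omega'$ and $p'$. With $x_i=x_i(-\tau)$ it follows that
\[
\tau\sum_i|x_i-\omega|^{-2}=\frac{\tau\im m_{-\tau}(\omega)}{\im\omega}=1+O(\delta)\,,
\]
and likewise for $\omega'$. Let $S=\sum_i(x_i-\omega)^{-1}(x_i-\omega')^{-1}$, so that $\tau|S|\le2$. The identity $m_{-\tau}(\omega)-m_{-\tau}(\omega')=(\omega-\omega')S$ gives $(p-p')(1-\tau S)=O(\delta)$. Finally,
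\[
\re(1-\tau S)=\frac\tau2\sum_i\Big|\frac1{x_i-\omega}-\frac1{x_i-\overline{\omega'}}\Big|^2+O(\delta)\ge\frac\tau2\sum_i\Big(\im\frac1{x_i-\omega}\Big)^2-C\delta\,.
\]
The numbers $\im(x_i-\omega)^{-1}$ sum to at least $c_0/4$. By Lemma~\ref{lem:dens}, half of this sum comes from the $O(\tau)$ particles within distance $C\tau$ of $\re\omega$. By the Schwarz inequality, $\re(1-\tau S)\ge c$. This proves~\eqref{reg}.
\end{proof}

\subsection{Flat solutions and removal of the mean velocity}

\begin{definition}\label{def:flat}
Let $Q=L^4$. A realization of a solution is $(L,\varrho)$-flat with exponent $\e$ if $|x_0(0)|\le1$ and there is $b_*\in\R$ such that, with $q_t(z)=m_t(z)-b_*-\ii\pi\varrho$,
\begin{equation}\label{flat}
|q_t(z)|\le L^\e\eta^{-1/2}\,,\qquad\sum_i\frac{\eta\,|b_i-b_*|}{|x_i-z|^2}\le\frac1Q\,,
\end{equation}
for all $t\in[-Q,0]$, $|E|\le Q$ and $1\le\eta\le Q$.
\end{definition}

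For constants $a$ and $\upsilon$, the process $x_i(t)-a-\upsilon t$ solves~\eqref{sde} with the same noise and with drift $b(t,\cdot+a+\upsilon t)-\upsilon$.

\begin{proposition}\label{prop:flat}
For any fixed exponent in Definition~\ref{def:flat}, the following hold w.o.p.
\begin{itemize}
\item[(1)] Let $n^c\le L\le n^{1/9}$. There is an integer $|a|\le n$ such that $y^{n,\varrho}-a$ is $(L,\varrho)$-flat.
\item[(2)] Let $L=N^{\alpha/16}$. On $\Xi$ we have $\widehat\varrho\le C$, and there are $a,\upsilon,\varrho\in N^{-2}\Z\cap[-N,N]$ with $|\varrho-\widehat\varrho|\le N^{-2}$ such that $x_i(t)-a-\upsilon t$ is $(L,\varrho)$-flat.
\end{itemize}
\end{proposition}

\begin{proof}
Since the exponent in $\ell$ is arbitrary, for the first part of~\eqref{flat} it suffices to show $q\lesssim\eta^{-1/2}$. We may also assume $\eta\ge\eta_*$. Indeed, $|\partial_zm|\le\im m/\eta$ and $\eta\im m$ increases with $\eta$, so Lemma~\ref{lem:dens} gives $m(E+\ii\eta)-m(E+\ii\eta_*)\lesssim1$ for $1\le\eta\le\eta_*$.

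(1) Take $b_*=0$, $|E|\le n^{3/4}$ and $\eta_*\le\eta\le\sqrt n$. If $\im m_t(z)\ge\pi\varrho/2$, the characteristic from $(t,z)$ reaches time $-T$ at a point $\omega$ with $|\omega|\le2n^{3/4}$ and $\im\omega\ge\eta$. A Riemann sum gives $m_{-T}(\omega)=\ii\pi\varrho+O(\eta^{-1}+n^{-1/4})$. By~\eqref{total}, without its last term, $|q_t(z)|\le C\ell^2\eta^{-1/2}$. Continuity in $t$, starting at $-T$, removes the assumption on $\im m_t(z)$.

To locate $y_0(0)$, apply~\eqref{ito} to a smooth step function of width $\sqrt n$ placed at $\pm n^{2/3}$. By Lemma~\ref{lem:dens}, the drift and the rate of quadratic variation are $\tO(1)$. So the number of particles to the right of $\pm n^{2/3}$ changes by $\tO(\sqrt n)$ during $[-T,0]$. Hence $|y_0(0)|\le n^{2/3}$, and we take for $a$ the nearest integer.

(2) Apply Proposition~\ref{prop:reg} with $r=\sqrt N$ and $z=x_0(0)+\ii\sqrt N$. Let $a$, $\upsilon$ and $\varrho$ be the grid points nearest to $x_0(0)$, $b(0,x_0(0))-\re m_0(z)$ and $\widehat\varrho$. Then $|\upsilon|+\widehat\varrho\le C$. Take $b_*=b(0,x_0(0))-\upsilon$. Since $(r/N)^{\alpha/2}=Q^{-1}$, \eqref{reg} gives $q\lesssim\eta^{-1/2}$. By~\eqref{drift} and Lemma~\ref{lem:dens}, the sum in~\eqref{flat} is $\tO((Q/N)^\alpha)$, which is less than $Q^{-1}$.
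\end{proof}

\section{Universal gaps for flat solutions}\label{sec:gap}

In Steps 1--4 below the large parameter is $L$, and $\ell=L^\e$. We prove the following comparison.

\begin{proposition}\label{prop:comp}
Let $\e$ be small enough and let $\varrho\in[1/A,A]$. Let $x$ and $y$ be solutions on $[-Q,0]$ driven by the same admissible noise. Their drifts and label sets may differ; the label sets contain $0$ and lie in $[-L^C,L^C]$. Then w.o.p., if both are $(L,\varrho)$-flat with exponent $\e$,
\[
\max_{|j|\le L^{1/10}}\big|x_j(0)-x_0(0)-y_j(0)+y_0(0)\big|\le L^{-1/3}\,.
\]
\end{proposition}

We cut all stochastic integrals into unit time intervals. Their parameters range over grids of mesh $Q^{-1}$ and of polynomial size. We work on the event where~\eqref{sums} and~\eqref{mart} hold for this family and both solutions are flat. The rest of the argument is deterministic.

\subsection{Step 1: Rigidity}

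Let $\theta_z(x)=\arctan((x-E)/\eta)$, so that $|\theta_z^{(p)}(x)|\le C\eta|x-z|^{-p-1}$ for $p=1,2,3$. Define
\[
h_t(z)=\sum_i\theta_z(x_i(t))+b_*\eta+\pi\varrho E\,.
\]
This function is harmonic, with $\partial_Eh=-\im q$ and $\partial_\eta h=-\re q$. Along a line $z_t=\zeta-\ii\pi\varrho t$, formula~\eqref{ito} gives, with $\theta=\theta_{z_t}$,
\begin{equation}\label{phase}
\dd\,h_t(z_t)=\bigg[-\frac12\im\big(q_t(z_t)^2\big)+\sum_i\Big(\frac{\sigma_i^2-1}2\theta''(x_i)+(b_i-b_*+u_i)\theta'(x_i)\Big)\bigg]\dd t+\sum_i\sigma_i\theta'(x_i)\,\dd B_i\,.
\end{equation}
Let $\mathcal N_t(E)$ be the number of particles in $(-\infty,E]$. From $\arctan d=\frac\pi2\operatorname{sgn}d-\frac d{1+d^2}+O(\frac1{1+d^2})$ and~\eqref{flat} we get
\begin{equation}\label{count}
h_t(E+\ii)=\pi\big(\varrho E-\mathcal N_t(E)+|I|/2\big)+\tO(1)\,.
\end{equation}

\begin{lemma}\label{lem:rig}
Both label sets contain all $|i|\le2L^2$. For $|i|,|j|\le2L^2$ and $s,t\in[-L^2,0]$,
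\begin{equation}\label{rig}
x_i(t)-x_j(s)-(i-j)/\varrho\lesssim(1+|i-j|+|t-s|)^{1/2}\,,
\end{equation}
and the same holds for $y$.
\end{lemma}

\begin{proof}
Consider~\eqref{phase} where $|E|\le CL^2$ and $1\le\eta\le CL^2$. By flatness, $\tO(r)$ particles lie within distance $r$ of $E$, for $1\le r\le Q$. By~\eqref{abel}, those within distance $Q$ contribute $\tO(\eta^{-1/2})$ to $\sum_iu_i\theta'(x_i)$. The others contribute $\tO(\eta/Q)$, since $\im m(E+\ii Q)\lesssim1$. The remaining drift terms and the rate of quadratic variation are $\tO(\eta^{-1})$. Thus, along grid lines, $h$ changes by $\tO((1+|t-s|)^{1/2})$ between times $s$ and $t$.

Since also $|\nabla h|\lesssim\eta^{-1/2}$, we can join any two points by going up to height $r=1+|E-E'|+|t-s|$, along a line, across and down. This gives $h_t(E+\ii)-h_s(E'+\ii)\lesssim r^{1/2}$. By~\eqref{count},
\[
\mathcal N_t(E)-\mathcal N_s(E')-\varrho(E-E')\lesssim r^{1/2}\,,\qquad|E|,|E'|\le3AL^2\,.
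\]
The claim follows, because $|x_0(0)|\le1$ and a unit interval contains $\tO(1)$ particles.
\end{proof}

We now define the quantity to be improved. Set $r=\lceil L^{1/10}\rceil$ and $K=\lceil r^{1/40}\rceil$. The letter $R$ will denote an integer. For $a\in Q^{-1}\Z$ with $|a|\le r^{3/4}$, let
\[
\Lambda(a)=L^{-1/2}+\max_{r\le R\le L^2}\ \sup_{-R\le t\le0}R^{-3/2}\Big(\sum_{|i|\le R}(x_i(t)-y_i(t)-a)^2\Big)^{1/2}\,.
\]
Choose a minimizer $a$ and put $\Lambda=\Lambda(a)$. By~\eqref{rig}, $\Lambda\le\Lambda(0)\lesssim r^{-1/2}$, and therefore $a\lesssim r^{1/2}$. Our goal is
\begin{equation}\label{goal}
\Lambda\lesssim L^{-1/2}\,.
\end{equation}

From now on $y$ stands for $y+a$, and $w=x-y$. The bounds~\eqref{flat} remain valid for $|E|\le Q/2$, and $w_i(t)\lesssim(r+|i|+|t|)^{1/2}$. For $r\le R\le L^{5/4}$, $t\in[-CR,0]$ and $p\ge2$, a dyadic decomposition gives
\begin{equation}\label{wb}
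\sum_{|i|\le CR}w_i^2\lesssim\Lambda^2R^3\,,\qquad\sum_{|i|\le CR}|w_i|\lesssim\Lambda R^2\,,\qquad\sum_{R<|i|\le L^2}\frac{|w_i|}{|i|^p}\lesssim\Lambda R^{2-p}\,.
\end{equation}

The particles with $|j|>L^2$ act through
\[
\Phi_t(z)=\Big(\sum_{|j|>L^2}\frac1{x_j-z}-b_*^x\Big)-\Big(\sum_{|j|>L^2}\frac1{y_j-z}-b_*^y\Big)\,,
\]
where superscripts indicate the solution. We claim that
\begin{equation}\label{far}
\Phi_t(z)\lesssim L^{-1/2}\,,\qquad|z|,|t|\le L^{3/2}\,.
\end{equation}
At $z=\ii L^{3/2}$, the function $\Phi_t$ differs from $q^x-q^y$ by at most $C\sum_{|j|\le L^2}|w_j|/(|j|+L^{3/2})^2$. Both quantities are $\tO(L^{-3/4})$. On the disc $|z|\le L^{3/2}$, each sum in $\Phi_t$ has derivative at most $CL^{-2}\im m(\ii L^2)\lesssim L^{-2}$. This proves~\eqref{far}.

\subsection{Step 2: Energy inequality}

\begin{lemma}\label{lem:energy}
For $r\le R\le L^{5/4}$ and $-2R\le s\le t\le0$,
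\begin{equation}\label{energy}
\sum_{|i|\le R}w_i(t)^2+\int_s^t\sum_{|i|,|j|\le R}\frac{(w_i-w_j)^2}{(1+|i-j|)^2}\,\dd\tau\lesssim\sum_{|i|\le4R}w_i(s)^2+\Lambda^2R^2(1+t-s)\,.
\end{equation}
This remains true if the shift $a$ is replaced by any grid point $a'$ with $a'-a\lesssim\Lambda r$.
\end{lemma}

\begin{proof}
Such a replacement preserves~\eqref{wb} and~\eqref{far}, so one proof covers both cases. Choose a smooth $0\le\chi\le1$ which equals one on $[-2R/\varrho,2R/\varrho]$, vanishes outside $[-3R/\varrho,3R/\varrho]$, and satisfies $|\chi^{(p)}|\le CR^{-p}$. Set
\[
\Psi(x,y)=\int_y^x\chi(\tau)(x-\tau)\,\dd\tau\,.
\]
Then $\partial_1\Psi=\int_y^x\chi$, $\partial_2\Psi=-\chi(y)(x-y)$ and $|(\partial_1+\partial_2)^p\Psi|\le CR^{-p}(x-y)^2$. By~\eqref{rig}, $\Psi(x_i,y_i)=w_i^2/2$ for $|i|\le R$, and $\Psi$ vanishes near $(x_i,y_i)$ for $7R/2<|i|\le4R$. We apply It\^o's formula to $\sum_{|i|\le4R}\Psi(x_i,y_i)$.

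Consider first a pair $i<j$ in $[-4R,4R]$. Let $\bar\chi(x,x')=\int_0^1\chi(x+\tau(x'-x))\,\dd\tau$, and let $\bar\chi_x$, $\bar\chi_y$ be its values at $(x_i,x_j)$ and $(y_i,y_j)$. The interaction of this pair contributes
\[
(\bar\chi_x\Delta x-\bar\chi_y\Delta y)\,\dd\Gamma^x_{ij}-\big(\chi(y_j)w_j-\chi(y_i)w_i\big)\,\dd\Gamma^y_{ij}\,.
\]
The first coefficient is nonpositive when $\Delta x=0$. The second, including its sign, equals $-\chi(y_i)\Delta x\le0$ when $\Delta y=0$. So we may discard the measures carried by collisions. Since
\[
\nabla\bar\chi(y_i,y_j)\cdot(w_i,w_j)=\frac{\chi(y_j)w_j-\chi(y_i)w_i-\bar\chi_y\Delta w}{\Delta y}\,,
\]
what remains is $\dd t$ times
\begin{equation}\label{pair}
-\bar\chi_y\frac{(\Delta w)^2}{\Delta x\,\Delta y}+\Big[\bar\chi_x-\bar\chi_y-\nabla\bar\chi(y_i,y_j)\cdot(w_i,w_j)\Big]\,.
\end{equation}
The first term is nonpositive. It gives the integral in~\eqref{energy}, because $\Delta x,\Delta y\lesssim1+|i-j|$. The bracket is a Taylor remainder, bounded by $CR^{-2}(w_i^2+w_j^2)$. Its sum over pairs is $\tO(\Lambda^2R^2)$.

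For $|i|\le7R/2$, the other drift terms of $x_i$ are $F_i^x=b_i^x+u_i+\sum_{|j|>4R}(x_i-x_j)^{-1}$, and similarly for $y_i$. Comparing the sum with $-m^y(y_i+\ii R)$ and using~\eqref{flat}, we get $F_i^y\lesssim1$. The second bound in~\eqref{flat}, at $z=x_i+\ii$, gives $|b_i^x-b_*^x|\le1/Q$, and likewise for $y$. Hence~\eqref{wb} and~\eqref{far} yield
\[
F_i^x-F_i^y\lesssim\sum_{4R<|j|\le L^2}\frac{|w_i|+|w_j|}{j^2}+\frac{|w_i|}{L^2}+L^{-1/2}\lesssim\frac{|w_i|}R+\Lambda\,.
\]
These terms therefore contribute
\[
\sum_i\Big[\partial_1\Psi\,(F_i^x-F_i^y)+(\partial_1+\partial_2)\Psi\,F_i^y\Big]\lesssim\sum_{|i|\le4R}\Big(\frac{w_i^2}R+\Lambda|w_i|\Big)\lesssim\Lambda^2R^2\,.
\]
The Brownian term is common to $x_i$ and $y_i$, so it acts through $\partial_1+\partial_2$. The It\^o correction is $O(R^{-2}\sum_iw_i^2)$. The rate of quadratic variation is $O(R^{-2}\sum_iw_i^4)=\tO(\Lambda^4R^4)$. Integrating in time and using~\eqref{mart} proves~\eqref{energy}.
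\end{proof}

\subsection{Step 3: Transport of local averages}

The part of $h^x_t-h^y_t$ coming from the labels $|j|>L^2$ and from $b_*$ has gradient of modulus $|\Phi_t|$. On the real segment $|E|\le L^{3/2}$ it equals a constant independent of $t$. Let $U_t$ be $h_t^x-h_t^y$ minus this constant. Then $U_t$ is harmonic, $|\nabla U_t|=|q^x_t-q^y_t|$, and by~\eqref{far},
\begin{equation}\label{U}
U_t(z)=\sum_{|j|\le L^2}\big(\theta_z(x_j)-\theta_z(y_j)\big)+\tO(\eta L^{-1/2})\,,\qquad|z|,|t|\le L^{3/2}\,.
\end{equation}

\begin{lemma}\label{lem:transport}
Fix $C$. For $r\le R\le L$, $-CR\le s\le t\le0$, $|z|\le CR$ and $\eta\ge R/K$,
\begin{equation}\label{transport}
U_t(z)-U_s\big(z+\ii\pi\varrho(t-s)\big)\lesssim\Lambda R/K\,.
\end{equation}
\end{lemma}

\begin{proof}
Moving the line through $(t,z)$ to the grid costs $\tO(1/Q)$. Subtract the identities~\eqref{phase} for $x$ and $y$ along it. Recall that $K^{10}\lesssim R$ and $\Lambda\ge L^{-1/2}$. We first list the terms that are $\tO(\Lambda/K)$ per unit time.
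\begin{itemize}
\item The terms with $b_i-b_*$ are at most $2/Q$.
\item By~\eqref{wb} and~\eqref{far}, $q^x-q^y\lesssim K^2\Lambda$. So the quadratic terms differ by $\tO(K^{5/2}\Lambda R^{-1/2})$.
\item For $|j|>L^2$ we treat each solution separately. The sum of $|\theta'|+|\theta''|$ over these particles is $\tO(R/L^2)$. This bounds their drift and the square root of their rate of quadratic variation.
\item For $KR<|j|\le L^2$, the differences of $\theta'$ and $\theta''$ between $x_j$ and $y_j$ are $O(R|w_j|/|j|^3)$. They sum to $\tO(\Lambda/K)$, which again bounds both drift and martingale.
\item For $|j|\le KR$, the terms with $\theta''$ differ by $\tO(K^5\Lambda/R)$. The difference of the martingales has rate of quadratic variation $\tO(K^7\Lambda^2/R)$.
\end{itemize}

It remains to bound the time integral of $\sum_{|j|\le KR}u_jd_jw_j$, where $d_j=\int_0^1\theta''(y_j+\tau w_j)\,\dd\tau$. We have $d_j\lesssim K^2R^{-2}$ and, by~\eqref{rig}, $d_i-d_j\lesssim K^3R^{-3}(1+|i-j|)$. Divide the labels into blocks $J$ of length between $\sqrt R$ and $3\sqrt R$. On each block, split $d_jw_j$ into its mean and the deviation from the mean. Apply~\eqref{sums} to the mean and $|u_j|\le\ell$ to the deviation. This gives
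\[
\sum_{j\in J}u_jd_jw_j\lesssim K^3R^{-9/4}\sum_{j\in J}|w_j|+K^2R^{-2}\sum_{i,j\in J}\frac{|w_i-w_j|}{1+|i-j|}\,.
\]
Sum over the blocks and integrate in time. By~\eqref{wb}, the first term gives $\tO(K^5\Lambda R^{3/4})$. The second involves $O(KR^{3/2})$ pairs during a time $O(R)$. By the Schwarz inequality and Lemma~\ref{lem:energy} at scale $KR$, it gives
\[
\tO\big(K^2R^{-2}(KR^{5/2})^{1/2}(\Lambda^2K^3R^3)^{1/2}\big)=\tO(K^4\Lambda R^{3/4})\,.
\]
Both are $\tO(\Lambda R/K)$.
\end{proof}

Set $\Lambda'=\Lambda/K+L^{-1/2}$ and $a_1=U_0(\ii r)/(\pi\varrho)$. By~\eqref{U} and~\eqref{wb}, $a_1\lesssim\Lambda r$.

\begin{corollary}\label{cor:U}
For $r\le R\le L$, $t\in[-2R,0]$ and $|E|\le CR$,
\[
U_t(E+\ii R/K)-\pi\varrho a_1\lesssim\Lambda'R\,.
\]
\end{corollary}

\begin{proof}
We first show that
\begin{equation}\label{grad}
|\nabla U_t(z)|\lesssim\Lambda'\qquad\text{if }\ |t|,|z|\le CR\ \text{ and }\ \eta\ge R/C\,.
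\end{equation}
Let $t_k=t-(2^k-1)R$ and $z_k=z+\ii\pi\varrho(t-t_k)$. If $2^kR\le L$, the harmonic function $U_{t_k}(\cdot)-U_{t_{k+1}}(\cdot+\ii\pi\varrho2^kR)$ is $\tO(2^kR\Lambda/K)$ on a disc of radius $c2^kR$ about $z_k$, by Lemma~\ref{lem:transport}. Hence $|\nabla U_{t_k}(z_k)-\nabla U_{t_{k+1}}(z_{k+1})|\lesssim\Lambda/K$. After $O(\log L)$ steps the height is of order $L$, where $|\nabla U|\lesssim L^{-1/2}$ by~\eqref{flat}. This proves~\eqref{grad}.

Now use~\eqref{transport} to move both $(t,E+\ii R/K)$ and $(0,\ii R)$ to time $-3R$. They arrive at heights of order $R$, where~\eqref{grad} compares the two values. Finally $U_0(\ii R)-U_0(\ii r)\lesssim\Lambda'R$, again by~\eqref{grad}.
\end{proof}

\subsection{Step 4: Improving the slope}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
Let $r\le R\le L$, $t\in[-2R,0]$, $|i|\le4R$ and $\eta=R/K$. At $z=y_i(t)+\ii\eta$ the sum in~\eqref{U} is $\sum_jp_jw_j$, where by~\eqref{rig}
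\[
p_j=\int_0^1\theta_z'(y_j+\tau w_j)\,\dd\tau=\big(1+\tO(KR^{-1/2})\big)\frac\eta{(j-i)^2/\varrho^2+\eta^2}\,.
\]
In particular $\sum_jp_j=\pi\varrho+\tO(1/K)$. By~\eqref{wb}, $\sum_{|j|>8R}p_j|w_i-w_j|\lesssim(|w_i|+\Lambda R)/K$. For $|j|\le8R$ we use the Schwarz inequality. Together with Corollary~\ref{cor:U}, this gives
\[
(w_i-a_1)^2\lesssim(\Lambda'R)^2+\frac{w_i^2}{K^2}+\frac RK\sum_{|j|\le8R}\frac{(w_i-w_j)^2}{(1+|i-j|)^2}\,.
\]
Sum over $i$, integrate in time and apply Lemma~\ref{lem:energy} at scale $8R$. We find
\[
\int_{-2R}^0\sum_{|i|\le4R}(w_i-a_1)^2\,\dd t\lesssim\delta^2\Lambda^2R^4\,,\qquad\delta^2=\frac1K+\frac1{L\Lambda^2}\le2\,.
\]
So for each $t\in[-R,0]$ there is $s\in[t-\delta R/2,t]$ with $\sum_{|i|\le4R}(w_i(s)-a_1)^2\lesssim\delta\Lambda^2R^3$. Let $a'$ be the grid point nearest to $a+a_1$. It is an allowed shift, since $a'\lesssim r^{1/2}$. Lemma~\ref{lem:energy} with this shift, and $\delta R\ge1$, give
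\[
\sum_{|i|\le R}\big(w_i(t)-(a'-a)\big)^2\lesssim\delta\Lambda^2R^3\,.
\]
For $L<R\le L^2$ the left side is $\tO(R^2)=\tO(R^3/L)$ by~\eqref{rig}. Since $a$ is a minimizer,
\[
\Lambda^2\le\Lambda(a')^2\lesssim\delta\Lambda^2+L^{-1}\lesssim K^{-1/2}\Lambda^2+L^{-1/2}\Lambda\,.
\]
As $K$ is a fixed power of $L$, the first term on the right is absorbed when $\e$ is small. This proves~\eqref{goal}. Taking $R=r$ and $t=0$ in the definition of $\Lambda$, we get $w_j(0)\lesssim r^{3/2}L^{-1/2}\lesssim L^{-7/20}$ for $|j|\le r$. The proposition follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{main}}

The estimates in Propositions~\ref{prop:flat} and~\ref{prop:comp} are uniform, so they hold simultaneously for polynomially many choices of the parameters.

For part (a), take $L=n^{1/9}$. Compare the integer translates of $y^{n,\varrho}$ and $y^{n',\varrho}$, for all $n\le n'\le n^2$ and all $\varrho$ in a grid of mesh $n^{-4}$. By Lemma~\ref{lem:map},
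\begin{equation}\label{lip}
\big|Y_j^{n,\varrho}-Y_j^{n,\varrho'}\big|\le2n\,|1/\varrho-1/\varrho'|\,.
\end{equation}
Hence, with probability $1-O(n^{-D})$, we have $|Y_j^{n,\varrho}-Y_j^{n',\varrho}|\le2n^{-1/27}$ for all such $n'$, all $|j|\le n^{1/90}$ and all $\varrho\in[1/A,A]$. Summing along $n,n^2,n^4,\dots$ gives the stated bound. The Borel--Cantelli lemma gives almost sure uniform convergence on $[1/A,A]$. Since $A$ may be enlarged, the convergence is locally uniform on $(0,\infty)$.

For part (b), take $L=N^{\alpha/16}$, and enlarge $A$ so that it covers the densities in Proposition~\ref{prop:flat}(2). Compare $x_i(t)-a-\upsilon t$ with the integer translates of $y^{N,\varrho}$, for all grid values of $a,\upsilon,\varrho$. On $\Xi$, w.o.p.\ one of these pairs is flat with $|\varrho-\widehat\varrho|\le N^{-2}$. Then
\[
\big|x_j(0)-x_0(0)-Y_j^{N,\varrho}(\xi)\big|\le N^{-\alpha/48}\,,\qquad|j|\le N^{\alpha/160}\,.
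\]
By~\eqref{lip} and part (a), replacing $Y_j^{N,\varrho}$ by $Y_j^{\widehat\varrho}$ costs $O(N^{-1/90})$. This proves Theorem~\ref{main}.\qed

\appendix

\section{Identification of the limits}

\begin{proof}[Proof of Corollary~\ref{cor}]
For fixed $\kappa>0$, $\im m_0(\ii\kappa N)$ converges in probability to $\int\kappa(x^2+\kappa^2)^{-1}\dd\mu(x)$. This tends to $\pi\varrho$ as $\kappa\to0$. For small $\kappa$, Proposition~\ref{prop:reg} with $r=\kappa N$ gives $|\pi\widehat\varrho-\im m_0(\ii\kappa N)|\le C\kappa^{\alpha/2}+o(1)$ with probability $1-o(1)$. So $\widehat\varrho\to\varrho$ in probability, and $\P(\Xi)\to1$ once $A$ is enlarged. For fixed $n$, Lemma~\ref{lem:map} shows that $Y^{n,\widehat\varrho}$ converges in law to $Y^{n,\varrho}(\xi)$. Now let $n\to\infty$ and use both parts of Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GM}]
Let $G(x)=\int_E^xH(y,y)^{-1/2}\dd y$. Then
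\[
\frac{G'(x)H(x,y)}{x-y}=\frac1{G(x)-G(y)}+g(x,y)\,,\qquad g(x,y)=\frac1{x-y}\Big[G'(x)H(x,y)-\frac{x-y}{G(x)-G(y)}\Big]\,.
\]
The bracket is smooth, is bounded with all its derivatives, and vanishes on the diagonal. So $g$ and its derivatives are $O(1/(1+|x-y|))$. Let $\mu_t^N$ be the empirical measure. By It\^o's formula, $x_i(\tau)=NG(\lambda_{k+i}(t_0+\tau/N))$ solves~\eqref{sde} with $u_i=0$ and $\sigma_i=G'(\lambda_{k+i})\sigma(t,\lambda_{k+i})$. In the original variables its drift is
\[
b=G'(x)f(t,x)+\int g(x,y)\,\dd\mu_t^N(y)+O(1/N)\,.
\]

To check~\eqref{drift} we need time regularity of the integral. Let $\varphi$ be smooth, with $\varphi''$ and $(1+|y|)\varphi'(y)$ bounded. After symmetrization, the interaction in $\dd\int\varphi\,\dd\mu_t^N$ has the bounded kernel
\[
\frac{H(y,y')\varphi'(y)-H(y',y)\varphi'(y')}{2(y-y')}\,.
\]
Thus $\int\varphi\,\dd\mu_t^N$ has bounded drift and quadratic variation $O(N^{-2})$. Apply this to $\varphi=g(x,\cdot)$, with $x$ in a grid of mesh $N^{-1/2}$ in a compact interval. By~\eqref{mart}, the integral is w.o.p.\ Lipschitz in $(t,x)$ up to an error $O(N^{-1/2})$. Hence~\eqref{drift} holds for some $\alpha>0$.

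The same computation shows that $\mu^N_{t_0+\tau/N}\to\mu$ for fixed $\tau$. So $\lambda_{k+i}(t_0+\tau/N)\to E$ in probability, and $\sigma_i(\tau)\to G'(E)\sigma(t_0,E)=\pm\sqrt{2/\beta}$. By Doob's inequality the noise converges in law to $\xi^\beta=\sqrt{2/\beta}\,B$. The image of $\mu$ under $G$ has density $\varrho_1=\varrho/G'(E)$ at $0$. By Corollary~\ref{cor} and the mean value theorem, the first sequence in the theorem converges in law to $\varrho_1Y^{\varrho_1}(\xi^\beta)$.

For every $\beta,a>0$, the law of $a\lambda^G$ is stationary for~\eqref{GM} with $H=1$, $\sigma^2=2/\beta$ and $f=-x/(2a^2)$; see~\cite{Dy}, and~\cite{CL,AG} for $\beta<1$. Its empirical measure converges to the dilated semicircle law. Choose $a=\varrho_{sc}(E')/\varrho_1$. Applying what we have just proved to this process shows that the second sequence has the same limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:active}(a),(b)]
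Put $x_i(\tau)=N(\lambda_{k+i}(t_0+\tau/N)-E)$. Its noise is $\xi^{\sigma,v,\gamma'}$ with $\gamma'=\gamma_N/N$. The process $\mathrm e^{2\gamma'\tau}\sum_{i\in J}\varsigma_i$ is a martingale in the filtration of the signs, so the Doob and Khintchine inequalities give~\eqref{adm} uniformly for bounded $\gamma'$. The noise converges in law to $\xi^{\sigma,v,\gamma}$, and (a) follows from Corollary~\ref{cor}.

For (b), the drift of $V=N^{-1}\sum_i\lambda_i^2$ is at most $C-V/2$. Hence $\E V\le2C$ in any stationary state. For test functions $\varphi$ as in the previous proof, $\int\varphi\,\dd\mu_t^N$ has bounded drift and vanishing quadratic variation. So the processes $(\mu^N_t)_{t\ge0}$ are tight. If $\varphi''$ is integrable, summation by parts and~\eqref{sums} give $N^{-1}\sum_i\varsigma_i\varphi'(\lambda_i)\lesssim N^{-1/2}$. Every limit point is therefore stationary and satisfies
\[
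\frac{\dd}{\dd t}\int\varphi\,\dd\mu_t=\frac12\iint\frac{\varphi'(x)-\varphi'(y)}{x-y}\,\dd\mu_t(x)\,\dd\mu_t(y)-\frac12\int x\varphi'(x)\,\dd\mu_t(x)\,.
\]
By~\cite{RS}, every continuous probability-valued solution of this equation converges to the semicircle law as $t\to\infty$. A stationary solution thus equals the semicircle law.
\end{proof}

\section{Long sums of active gaps}

\begin{proof}[Proof of Theorem~\ref{thm:active}(c)]
Here $j$ is the large parameter, and the forces $u_i=v\varsigma_i$ are independent and constant in time. Take $n=j^{90}$ and $L=j^{10}$. By Theorem~\ref{main}(a), we may replace $Y_j^\varrho$ by $Y_j^{n,\varrho}$. Let $y$ be the flat translate of $y^{n,\varrho}$ from Proposition~\ref{prop:flat}. A union bound over the translations lets us apply~\eqref{mart} and Lemma~\ref{lem:rig} to it.

Let $z=\ii$ and $z'=j/\varrho+\ii$. By~\eqref{rig}, the number $j'=\mathcal N_0(j/\varrho)-\mathcal N_0(0)$ satisfies $j'-j\lesssim j^{1/2}$ and $y_{j'}(0)=j/\varrho+\tO(1)$. Applying~\eqref{rig} once more to the labels $j$ and $j'$, and using~\eqref{count}, we get
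\[
h_0(z')-h_0(z)=\pi\varrho\big(Y_j^{n,\varrho}-j/\varrho\big)+\tO(j^{1/4})\,.
\]

Integrate~\eqref{phase} over $[-j^2,0]$ along the lines ending at $z$ and $z'$. At time $-j^2$ the two values of $h$ differ by $\tO(1)$, because $|\nabla h|\lesssim1/j$ at that height. The terms with $q^2$ and $\theta''$, and the rate of quadratic variation, are $\tO(1/\eta)$. Their contribution is $\tO(1)$, where we now use~\eqref{mart} on the whole time interval. The forces with $|i|>L^2$ contribute $\tO(j^4/L^2)$. With $\psi_\tau=\theta'_{z'+\ii\pi\varrho\tau}-\theta'_{z+\ii\pi\varrho\tau}$, we are left with
\[
h_0(z')-h_0(z)=\int_0^{j^2}\sum_{|i|\le L^2}u_i\,\psi_\tau(y_i(-\tau))\,\dd\tau+\tO(1)\,.
\]

Next we replace $y_i$ by $i/\varrho$. The error in the integrand is
\[
\int_\R\psi_\tau'(x)\sum_{|i|\le L^2}u_i\big(\mathbf 1(y_i>x)-\mathbf 1(i/\varrho>x)\big)\,\dd x\,.
\]
Up to sign, the inner sum is a sum of $u_i$ over an interval of $\tO((1+|x|+\tau)^{1/2})$ labels. By~\eqref{sums} it is $\tO((1+|x|+\tau)^{1/4})$. The error is thus $\tO(j^{1/4}/(1+\tau))$ for $\tau\le j$ and $\tO(j\tau^{-7/4})$ for $\tau\ge j$. Its time integral is $\tO(j^{1/4})$. We conclude that w.o.p.
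\[
\pi\varrho\big(Y_j^{n,\varrho}-j/\varrho\big)=\sum_{|i|\le L^2}c_iu_i+\tO(j^{1/4})\,,
\]
with the deterministic coefficients
\[
c_i=\int_0^{j^2}\psi_\tau(i/\varrho)\,\dd\tau=\frac1{2\pi\varrho}\log\frac{i^2+\varrho^2}{(i-j)^2+\varrho^2}+O\Big(\frac j{j^2+|i|}\Big)\,.
\]
They satisfy $\max_i|c_i|=O(\log j)$ and
\[
\frac1j\sum_ic_i^2\longrightarrow\frac1{\pi^2\varrho^2}\int_\R\log^2\Big|\frac x{x-1}\Big|\,\dd x=\frac1{\varrho^2}\,.
\]
The last equality holds because $\pi^{-1}\log|x/(x-1)|$ is the Hilbert transform of $\mathbf 1_{[0,1]}$, and so has $L^2$ norm one. Lindeberg's theorem gives~\eqref{clt}.
\end{proof}

\end{document}
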